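\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\delbar}{\overline{\partial}}

\begin{document}

\title[Bihermitian metrics on non-K\"ahler surfaces]
{Bihermitian metrics on complex surfaces with odd first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the compact complex surfaces with odd first Betti number which admit a bihermitian structure, together with the divisors along which the two complex structures can agree up to sign. In particular, we obtain the first bihermitian metrics on intermediate Kato surfaces, and determine exactly which of these surfaces carry one. Along the way we find all the Lee classes of locally conformally K\"ahler metrics on every Kato surface.
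\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected $4$-manifold. A {\it bihermitian structure} on $M$ is a Riemannian metric $g$ together with two $g$-orthogonal complex structures $J_+,J_-$ which define the same orientation and satisfy $J_+\neq\pm J_-$ somewhere. The set where $J_+=\pm J_-$ supports a natural effective divisor $D$ of the complex surface $(M,J_+)$, which we call the {\it divisor} of the structure. The structure is {\it strongly bihermitian} when $D=0$. The basic existence problem is the following (see \cite{AD}).

\vspace{0.2cm}
\noindent{\it Question 1.} Which compact complex surfaces $X=(M,J)$ carry a bihermitian structure with $J_+=J$?

\vspace{0.2cm}
If $b_1(X)$ is even, they are those with $H^0(X,\cK^{-1})\neq0$, by \cite{AGG} and a theorem of Goto~\cite{goto}. If $b_1(X)$ is odd, Apostolov and Dloussky~\cite{AD} settled the case $D=0$, where only certain Hopf surfaces occur. In general the minimal model of $X$ must be a Hopf or a Kato surface \cite{A,AD,D06}. Examples with $D\neq0$ are known on Hopf surfaces \cite{ABD,SU}, on hyperbolic Inoue surfaces and parabolic Inoue surfaces of real type \cite{lebrun,FP10,FP19}, and on blow-ups of these \cite{CG,FP10}. For the Kato surfaces of intermediate type there are obstructions \cite{AD23}, but no example has been found; see Question~5.3 in Pontecorvo's survey~\cite{P}.

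The purpose of this paper is to answer Question~1 completely. For a surface $X$ of class VII, let $\tilde X\to X$ be the infinite cyclic covering and $\gamma$ a generator of its group. For $\mu>0$, let $\cL_\mu$ be the flat line bundle whose sections are the functions on $\tilde X$ with $\gamma^*u=\mu u$. Its Gauduchon degree is a non-zero multiple of $\log\mu$, and we choose $\gamma$ so that the degree is negative for $\mu>1$. For Hopf and Kato surfaces, $\gamma$ is then induced by a contraction. We put $k(X)=1$ if the minimal model of $X$ is a Hopf or an Enoki surface. For the other Kato surfaces and their blow-ups, $k(X)>1$ is the factor by which $\gamma$ multiplies the Green function; it is read off the normal forms recalled in Section~\ref{s:lck}.

\begin{thm}\label{main}
Let $X=(M,J)$ be a compact complex surface with odd first Betti number, and $D\ge0$ a divisor on $X$. There is a bihermitian structure with $J_+=J$ and divisor $D$ if and only if the minimal model of $X$ is a Hopf or a Kato surface, $\cO(D)\cong\cK^{-1}\otimes\cL_\mu$ for some $\mu>0$, and either
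\begin{enumerate}
\item[\rm (i)] $\mu>k(X)$, or
\item[\rm (ii)] $\mu=1$ and $D$ is disconnected.
\end{enumerate}
\end{thm}

The case $D=0$ is the main theorem of \cite{AD}. Case (ii) consists of the structures which are conformal to twisted generalized K\"ahler ones \cite[Rem.~2]{AD}. A pair $(X,D)$ as in the theorem is obtained from a minimal one by successive blow-ups, each at an arbitrary point of the current divisor. The minimal surfaces are as follows.

\begin{cor}\label{list}
A minimal compact complex surface with odd first Betti number admits a bihermitian structure if and only if it is one of the following.
\begin{enumerate}
\item[\rm (a)] A Hopf surface whose fundamental group, in suitable coordinates, is diagonal, or lies in $\R_+^*\cdot SU(2)$, or consists of maps $(z,w)\mapsto(c^nz+bw^n,cw)$ with $c^\ell\in\R_+^*$, for fixed integers $n\ge1$ and $1\le\ell\le n+1$.
\item[\rm (b)] A parabolic or hyperbolic Inoue surface.
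\item[\rm (c)] An intermediate Kato surface with germ $(\lambda w^sz+P(w),w^k)$, where $k-1$ divides $s$ and $\lambda$ is real with $0<\lambda<k^{-2}$.
\end{enumerate}
\end{cor}

For example, the intermediate surface with germ $(\lambda wz+w,w^2)$, which has $b_2=2$, is bihermitian exactly when $\lambda\in(0,\frac14)$. In (b) no reality condition is needed.

The proof has two new ingredients. The first concerns locally conformally K\"ahler (lcK) metrics. Up to a conformal factor, an lcK metric with Lee bundle $\cL_\mu$ is a closed positive $(1,1)$-form with values in $\cL_\mu^{-1}$. Brunella~\cite{brunella} constructed such metrics on every Kato surface, for arbitrarily large $\mu$. We find the exact range.

\begin{thm}\label{lck}
Let $X$ be a Kato surface or a blow-up of one, and let $\mu>0$. The following are equivalent:
\begin{enumerate}
\item[\rm (i)] $\mu>k(X)$;
\item[\rm (ii)] $X$ has an lcK metric with Lee bundle $\cL_\mu$;
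\item[\rm (iii)] $X$ has a closed real $2$-form with values in $\cL_\mu^{-1}$ whose $(1,1)$-part is positive definite.
\end{enumerate}
\end{thm}

The implication (iii)$\Rightarrow$(i) is due to Apostolov and Dloussky~\cite{AD23}. They asked whether their bound is sharp and whether (ii) and (iii) are equivalent; the answer to both questions is yes. Theorems~\ref{main} and \ref{lck} also show that a bihermitian structure with $\mu>1$ forces the existence of an lcK metric with Lee bundle $\cL_\mu$. This is the half of the conjecture of Apostolov--Bailey--Dloussky which was left open in \cite{ABD}.

The second ingredient is an elementary toric construction. It treats all the surfaces in case (ii) of Theorem~\ref{main}, including all blow-ups, without twistor theory. The global spherical shell conjecture is not used anywhere.

\section{Bihermitian structures -- preliminary results}\label{s:prelim}

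We write $d^c=i(\delbar-\partial)$, and $p=-\frac14{\rm trace}(J_+J_-)$ for the angle function, so that $p=\pm1$ exactly where $J_+=\pm J_-$. The commutator $[J_+,J_-]$ defines a holomorphic section of $\cK^{-1}$ twisted by a real flat bundle, whose norm is a constant multiple of $\sqrt{1-p^2}$ \cite{AGG}. Its zero divisor is $D$. We shall use the following known facts.

\begin{prop}\label{known}
Let $X$ have odd first Betti number and a bihermitian structure with divisor $D$.
\begin{enumerate}
\item[\rm (a)] \cite{A,AD,D06} The minimal model of $X$ is a Hopf or a Kato surface, and $\cO(D)\cong\cK^{-1}\otimes\cL_\mu$ with $\mu\ge1$.
\item[\rm (b)] \cite[Prop.~4]{AGG}, \cite[Prop.~2.4]{ABD} If $p$ omits one of the values $\pm1$, in particular if $D$ is connected or zero, then $\mu\neq1$, and there is a closed real $2$-form with values in $\cL_\mu^{-1}$ whose $(1,1)$-part is positive definite.
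\end{enumerate}
\end{prop}

Let $\pi:X\to X'$ be the blow-up of a point, with exceptional curve $E$. The sections of $\cK^{-1}\otimes\cL_\mu$ on $X$ are the lifts of those sections on $X'$ which vanish at the centre. The divisors are related by $D=\pi^*D'-E$, so they have the same number of connected components.

Now let $X$ be of class VII. Fix a non-zero section $\sigma$ of $\cK^{-1}\otimes\cL_\mu$ with divisor $D=D_++D_-$, where $D_\pm\geq 0$ have disjoint supports. Write $\Omega=\sigma^{-1}=\Phi+i\Psi$. A {\it partner} of $\Omega$ is a closed real $2$-form $\Psi'$ on $X\setminus D$, with values in $\cL_\mu^{-1}$, such that
\[
(\Phi+i\Psi')^2=0\quad\text{and}\quad\Psi'\mp\Psi\ \text{ extends smoothly across }D_\pm .
\]
The $(1,1)$-part $F$ of $\Psi'$ with respect to $J$ is then smooth on $X$. The next lemma extends across $D$ the criterion of \cite[Thm.~2]{AGG} and \cite{hitchin}.

\begin{lemma}\label{partner}
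Let $\Psi'$ be a partner of $\Omega$. There is a complex structure $J'$ on $M$ for which $\Omega'=\Phi+i\Psi'$ is the inverse of a holomorphic section $\sigma'$ of $\cK_{J'}^{-1}\otimes\cL_\mu$ vanishing on $D$. If $F>0$, then $J$ and $J'$ belong to a bihermitian structure with divisor $D$.
\end{lemma}
\begin{proof}
On $X\setminus D$ the form $\Omega'$ is closed, $\Omega'^2=0$ and $\Omega'\wedge\bar\Omega'=\Omega\wedge\bar\Omega$. So it is a holomorphic volume form for the complex structure $J'=-\Phi^{-1}\Psi'$. The bivector $\Phi^{-1}$ is a constant multiple of ${\rm Re}\,\sigma$, hence smooth on $M$. Therefore $J'=\pm J-\Phi^{-1}(\Psi'\mp\Psi)$ extends smoothly across $D_\pm$. So does $\sigma'$, which is determined by $J'$ and by ${\rm Re}\,\sigma'={\rm Re}\,\sigma$. Integrability and holomorphy extend by continuity.

Suppose $F>0$. The metric $g=F(\cdot,J\cdot)$ on $\tilde X$ defines a conformal class on $M$. Off $D$, the relations $\Phi\wedge\Psi'=0$ and $\Psi'^2=\Phi^2$ give
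\[
\Psi'=p\Psi+F,\qquad F^2=(1-p^2)\Phi^2
\]
for some function $p$. Thus $\Phi$ and $\Psi'$ are orthogonal self-dual forms of equal length. It follows that $J'$ is $g$-orthogonal and positively oriented, and that $p$ is the angle function. Finally, $1-p^2=F^2/\Phi^2$ is a constant multiple of $|\sigma|_g^2$, so the divisor is $D$.
\end{proof}

To achieve $F>0$ we use the deformation argument of \cite[\S3]{ABD}, which has its origin in work of Hitchin, Gualtieri and Goto. We need it for a form $\beta$ which is positive only on part of $X$.

\begin{lemma}\label{deform}
Let $\Psi'$ be a partner of $\Omega$ with $F\ge0$ on $X$ and $F>0$ outside a compact set $N$. Assume that $\mu>1$ and $J'=J$, or that $\mu=1$ and $D\ne0$. Let $\beta$ be a closed real form with values in $\cL_\mu^{-1}$, of type $(1,1)$ for $J'$, whose $J$-invariant part is positive definite on $N$. Then $X$ has a bihermitian structure with divisor $D$.
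\end{lemma}
\begin{proof}
Types and operators refer to $J'$. Multiplication by $\sigma'$ embeds $H^0(\cK\otimes\cL_\mu)$ in the space of holomorphic sections of $\cL_\mu^2$ vanishing on $D$, and this space is zero under either assumption. By Serre duality $H^{0,2}(\cL_\mu^{-1})=0$. So the Laplacian $\square=\delbar\,\delbar^*$ on $\cL_\mu^{-1}$-valued $(0,2)$-forms is invertible.

For such a form $\eta$, put $B=t\beta+2\,{\rm Re}\,d\delbar^*\eta$. This is a closed real form with $B^{0,2}=\square\eta$. The equation $(\Omega'+iB)^2=0$ reads
\[
2i\,\square\eta=\sigma'\lrcorner\,(t\beta+2\,{\rm Re}\,d\delbar^*\eta)^2,
\]
where $\sigma'\lrcorner$ is the smooth bundle map which, off $D$, inverts $\Omega'\wedge:\Lambda^{0,2}\to\Lambda^{2,2}$. The implicit function theorem in $C^{2,\alpha}$ gives a solution $\eta=O(t^2)$ for small $t$. The equation is elliptic at this solution, so $\eta$ is smooth.

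Now $\Psi'+B$ is a partner of $\Omega$, with $J$-invariant part $F+t\beta^{1,1}_J+O(t^2)$. For small $t>0$ this is positive both on a fixed neighbourhood of $N$ and on its compact complement. Lemma~\ref{partner} applies.
\end{proof}

\section{Lee classes on Kato surfaces--Proof of Theorem~\ref{lck}}\label{s:lck}

We first recall the structure of a Kato surface $S$, that is, a minimal surface with $b_2>0$ and a global spherical shell \cite{D84,D88,DO,favre,OT}. Let $\Lambda$ be the union of its rational curves. The preimage $\tilde\Lambda\subset\tilde S$ has normal crossings and smooth rational irreducible components, and it has one or two connected components.

There are a contracting germ $f$ of $(\C^2,0)$, an open set $U\subset\tilde S$ with $\gamma(U)\subset U$ and $\bigcup_j\gamma^{-j}(U)=\tilde S$, and a holomorphic map $\varpi$ from $U$ onto a neighbourhood of $0$, such that $\varpi\circ\gamma=f\circ\varpi$. The map $\varpi$ is an isomorphism away from $\varpi^{-1}(0)$, which is a union of rational curves. The germ has one of the following forms, where $P$ is a polynomial with $P(0)=0$.
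\begin{enumerate}
\item[(E)] {\it Enoki surfaces}: $f=(w^nz+P(w),\alpha w)$ with $n\ge1$ and $0<|\alpha|<1$. Put $k=1$, $G=\log|w|$ and $W=\C\times\C^*$. The case $P=0$ gives the {\it parabolic Inoue} surfaces.
\item[(I)] {\it Intermediate surfaces}: $f=(\lambda w^sz+P(w),w^k)$ with $\lambda\in\C^*$, $s\ge1$ and $k\ge2$. Put $G=\log|w|$ and $W=\C\times\{0<|w|<1\}$.
\item[(H)] {\it Inoue--Hirzebruch surfaces}: $f$ is the monomial map of a matrix $A\in GL(2,\Z)$ with non-negative entries and an irrational eigenvalue $k>1$. Put $G=a_1\log|z|+a_2\log|w|$, where $a_1,a_2>0$ are chosen so that $G\circ f=kG$; then $a_1/a_2$ is irrational. Put $W=\{G<0\}\subset(\C^*)^2$. The surface is {\it hyperbolic Inoue} if $\det A=1$, and {\it half Inoue} otherwise.
\end{enumerate}
This defines $k=k(S)$. Except on parabolic and hyperbolic Inoue surfaces, $\Lambda$ is connected and contains all the curves of $S$. In cases (I) and (H) the intersection matrix of the curves is negative definite.

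In each case $f$ is a locally biholomorphic self-map of $W$, and all its orbits tend to $0$. Hence $\iota=\gamma^{-j}\circ\varpi^{-1}\circ f^j$, for $j$ locally large, is a locally biholomorphic map $W\to\tilde S\setminus\tilde\Lambda$. It satisfies $\iota\circ f=\gamma\circ\iota$, and its image meets every $\gamma$-orbit in $\tilde S\setminus\tilde\Lambda$.

The function $G\circ\varpi$ extends to a plurisubharmonic function $G$ on $\tilde S$, the {\it Green function}. It satisfies $\gamma^*G=G+\log|\alpha|$ in case (E), and $G<0$, $\gamma^*G=kG$ otherwise. Moreover
\begin{equation}\label{green}
dd^cG=2\pi[Z_0],\qquad Z_0=\sum_{C\subset\tilde\Lambda}g_CC,\qquad g_C>0,\quad g_{\gamma C}=kg_C .
\end{equation}
In particular $Z_0\cdot C=0$ for every component $C$ of $\tilde\Lambda$.

For $0<\nu<1$ put
\[
\phi_\nu=e^{G\log\nu/\log|\alpha|}\ \text{ in case (E)},\qquad\phi_\nu=(-G)^{\log\nu/\log k}\ \text{ otherwise}.
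\]
This function is continuous and vanishes exactly on $\tilde\Lambda$. Off $\tilde\Lambda$, the form $dd^c\phi_\nu$ is a positive multiple of $dG\wedge d^cG$. For $1<\nu\le k$ put $\phi_\nu=-(-G)^{\log\nu/\log k}$. All the $\phi_\nu$ are increasing convex functions of $G$. They are plurisubharmonic but not pluriharmonic, and $\gamma^*\phi_\nu=\nu\phi_\nu$.

\begin{proof}[Proof of Theorem~\ref{lck}]
Clearly (ii) implies (iii). Let $\omega$ be as in (iii). Then $\mu\neq1$, since no symplectic form tames a surface with odd $b_1$ (see \cite{AD16}). If $\mu\le k$, pull $\phi_\mu$ back to $\tilde X$. Then $\int_Xdd^c\phi_\mu\wedge\omega$ is positive, while it vanishes by Stokes' theorem. This is the argument of \cite{AD23} for (iii)$\Rightarrow$(i).

It remains to prove (i)$\Rightarrow$(ii). Blowing up a point preserves the existence of an lcK metric with a given Lee bundle \cite{vuletescu}, so we may take $X=S$ minimal. Let $\mu>k$, and let $\cZ$ be the space of smooth closed real $(1,1)$-forms with values in $\cL_\mu^{-1}$. Suppose that $\cZ$ misses the open convex cone of positive definite forms. As in \cite{HL}, the Hahn--Banach theorem gives a non-zero positive $(1,1)$-current $T$ with values in $\cL_\mu$ which annihilates $\cZ$. In particular $dd^cT=0$. We also regard $T$ as a current on $\tilde S$ with $\gamma^*T=\mu T$.

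\smallskip
{\it Step 1: $T\wedge dG\wedge d^cG=0$ off $\tilde\Lambda$.} Let $\phi=\phi_{1/\mu}$, and let $\rho$ be a smooth positive section of $\cL_\mu^{-1}$. Choose a smooth convex function $\chi$ with $\chi(t)=1$ for $t\le\frac12$ and $\chi(t)=t$ for $t\ge\frac32$. The function $Q(a,b)=b\chi(a/b)$ is convex and homogeneous of degree one, and its partial derivatives $Q_a,Q_b$ lie in $[0,1]$. So $\psi_\varepsilon=Q(\phi,\varepsilon\rho)$ is a smooth section of $\cL_\mu^{-1}$, equal to $\varepsilon\rho$ near $\Lambda$, and
\[
dd^c\psi_\varepsilon\ge Q_a\,dd^c\phi+\varepsilon Q_b\,dd^c\rho .
\]
Since $dd^c\psi_\varepsilon\in\cZ$, we get
\[
0=\langle T,dd^c\psi_\varepsilon\rangle\ge\int_{\{\phi>2\varepsilon\rho\}}T\wedge dd^c\phi-c\,\varepsilon
\]
with $c$ independent of $\varepsilon$. The claim follows by letting $\varepsilon\to0$.

\smallskip
{\it Step 2: $T$ is supported on $\Lambda$.} In cases (E) and (I), use the coordinates $(\xi,\zeta)=(z,w)$ on $W$. In case (H), use the coordinates $\xi=\log z$ and $\zeta=a_1\log z+a_2\log w$ on the universal covering of $W$. In all cases $\xi$ ranges over the whole of $\C$, and $G$ depends only on $\zeta$.

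By Step~1 and positivity, $\iota^*T=\tau\,i\,d\zeta\wedge d\bar\zeta$ for a positive measure $\tau$. The equation $dd^cT=0$ says that $\tau$ is harmonic in $\xi$. Integrating $\tau$ against a non-negative test function of $\zeta$ gives a non-negative harmonic function on $\C$, which must be constant. Hence $\iota^*T$ is the pull-back of a positive measure $\nu$ on the $\zeta$-domain.

In cases (E) and (I) let $\nu_0=G_*\nu$. In case (H), $\nu$ is invariant under the dense subgroup $2\pi i(a_1\Z+a_2\Z)$ of $i\R$. So $\nu=\nu_0\otimes d\,{\rm Im}\,\zeta$ for a measure $\nu_0$ in the variable $G={\rm Re}\,\zeta$. In the three cases $f$ acts on $\zeta$ by $\alpha\zeta$, $\zeta^k$ and $k\zeta$ respectively. The second map is a covering of degree $k$, and the third multiplies ${\rm Im}\,\zeta$ by $k$. Therefore $f^*\iota^*T=\mu\,\iota^*T$ gives
\begin{equation}\label{scaling}
\nu_0(I')=\frac{\mu}{k}\,\nu_0(I)
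\end{equation}
for every interval $I$, where $I'=I+\log|\alpha|$ in case (E) and $I'=kI$ otherwise.

On the other hand, $\varpi$ is an isomorphism near a point $(z_0,0)$ with $z_0\neq0$ small, so $T$ has finite mass there. Integrating $T\wedge i\,dz\wedge d\bar z$ over $\{|z-z_0|<\delta,\ 0<|w|<\delta\}$ shows that $\nu_0((-\infty,-R))<\infty$ for large $R$. As $\mu>k$, this is compatible with \eqref{scaling} only if $\nu_0=0$. Thus $T$ vanishes off $\Lambda$.

\smallskip
{\it Step 3: $T=[Z]$ for a real divisor $Z=\sum d_CC\geq0$ on $\tilde S$.} Near a smooth point of $\tilde\Lambda$, take coordinates with $\tilde\Lambda=\{w=0\}$. Testing $dd^cT=0$ on $|w|^2$ times a cut-off function gives $T\wedge i\,dw\wedge d\bar w=0$. So, away from the nodes, $T$ is the integration current of each component $C$ weighted by a non-negative harmonic function. This function is a constant $d_C$, because it is defined on a sphere with finitely many punctures.

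The difference $T-[Z]$ is positive, $dd^c$-closed and supported at the nodes. Testing it on $|z|^2+|w|^2$ times a cut-off function shows that it is zero. Note that $d_{\gamma C}=\mu d_C$.

\smallskip
{\it Step 4: the contradiction.} Let $\beta_C$ be a compactly supported Chern form of $\cO(C)$ on $\tilde S$. The locally finite sum $\sum_j\mu^j(\gamma^j)^*\beta_C$ belongs to $\cZ$, and its pairing with $T$ on $S$ equals $Z\cdot C$. Hence $Z\cdot C=0$ for all $C$. In particular, if $d_C=0$, then $Z$ vanishes on the whole connected component of $C$. We keep only the connected components on which $Z\neq0$.

Put $r_C=d_C/g_C>0$ and $c_{CC'}=g_Cg_{C'}\,C\cdot C'\ge0$ for $C\ne C'$. From $Z\cdot C=Z_0\cdot C=0$ we get
\[
\sum_{C'\neq C}c_{CC'}(r_{C'}-r_C)=0 .
\]
Under $\gamma$, the numbers $r_C$ are multiplied by $\mu/k>1$ and the $c_{CC'}$ by $k^2$. Define $t\ge1$ by $(\mu/k)^{t-1}=k^2$. Then $c_{CC'}(r_{C'}-r_C)r_C^{-t}$ is $\gamma$-invariant. Summing it over the finitely many $\gamma$-orbits of adjacent pairs $(C,C')$, and symmetrizing, we find
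\[
\sum c_{CC'}(r_{C'}-r_C)(r_C^{-t}-r_{C'}^{-t})=0 .
\]
All the terms are non-negative, so $r$ is constant on each connected component. But $\gamma^2$ preserves each component and multiplies $r$ by $(\mu/k)^2\ne1$. This contradiction proves (ii).
\end{proof}

\section{Surfaces with a disconnected anti-canonical divisor}\label{s:toric}

In this section $\mu=1$. Our aim is the following result.

\begin{prop}\label{gk}
Let $X$ be a Hopf or Kato surface, or a blow-up of one. Every disconnected effective anti-canonical divisor on $X$ is the divisor of a bihermitian structure.
\end{prop}

We begin with the list of minimal models (compare \cite{D06,FP10}). Recall from \cite{kodaira} that the group $\Gamma$ of a Hopf surface acts on $\C^2$ and contains a central contraction $\gamma_0$ generating a subgroup of finite index. In suitable coordinates, either $\gamma_0=(\alpha_1z,\alpha_2w)$ with $0<|\alpha_1|\le|\alpha_2|<1$, or $\gamma_0=(\alpha^nz+w^n,\alpha w)$. In the second case $\{w=0\}$ is the only curve on the surface.

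\begin{lemma}\label{models}
Let $S=\hat S/\Gamma$ be a Hopf or Kato surface, with universal covering $\hat S$, and let $D$ be a disconnected effective anti-canonical divisor. Then $D$ is the polar divisor of $\Omega=d\log z\wedge d\log w$ in one of the following models.
\begin{enumerate}
\item[\rm (1)] $\hat S=\C^2\setminus\{0\}$ and $\Gamma$ is diagonal.
\item[\rm (2)] $S$ is parabolic Inoue. Here $\hat S=Y\cup\{z=0,\,w\neq0\}$, where $Y$ is the toric surface with charts $(zw^j,z^{-1}w^{1-j})\in\C^2$, $j\in\Z$, and $\Gamma$ is generated by $(w^nz,\alpha w)$.
\item[\rm (3)] $S$ is hyperbolic Inoue, $D=\Lambda$ consists of two cycles, and $S\setminus D=W/\langle f\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a Hopf surface $\gamma_0$ must be diagonal, and $D$ is the divisor of $P\,\partial_z\wedge\partial_w$ with $P\circ\gamma_0=\alpha_1\alpha_2P$. So either $\alpha_1=\alpha_2$ and $P$ is a quadratic form, or $P=w(az+bw^n)$, where $b=0$ unless $\alpha_1=\alpha_2^n$. As $D$ is disconnected, a change of coordinates commuting with $\gamma_0$ makes $P=zw$, and $\Gamma$ preserves each axis. An element of $\Gamma$ then has the form $(zv_1,wv_2)$, where the $v_i$ are $\gamma_0$-invariant and hence constant.

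On a Kato surface every rational curve $C$ satisfies
\begin{equation}\label{adjunction}
D\cdot C=-\cK\cdot C\le0,
\end{equation}
so it lies in $D$ as soon as it meets $D$. Hence $D$ is connected unless $S$ is parabolic or hyperbolic Inoue. The models (2) and (3) are Inoue's descriptions of these surfaces \cite{inoue}. They have no non-constant meromorphic functions, so $D$ is their only effective anti-canonical divisor.
\end{proof}

In each model the compact torus $T^2$ acts on $\hat S$. Write $(\log z,\log w)=x+i\theta$ with $x,\theta\in\R^2$, and put $[a,b]=a_1b_2-a_2b_1$. Then
\[
\Phi=dx_1\wedge dx_2-d\theta_1\wedge d\theta_2,\qquad\Psi=[dx,d\theta].
\]
Let $x\mapsto y$ be a map with Jacobian $1$, and put
\begin{equation}\label{ansatz}
\Psi'=[dy,d\theta]=dy_1\wedge d\theta_2-dy_2\wedge d\theta_1 .
\end{equation}
Then $\Phi+i\Psi'=d(y_1+i\theta_1)\wedge d(y_2+i\theta_2)$ is closed and has square zero. The form $F$ is positive exactly where the quadratic form $q=[dy,dx]$ is. An element of $\Gamma$ acts on $x$ and on $\theta$ by affine maps with the same linear part in $SL(2,\Z)$. It preserves $\Psi'$ if it also acts on $y$ by an affine map with this linear part.

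Such maps can be produced from convex functions. For a related description of toric generalized K\"ahler structures, see \cite{boulanger}.

\begin{lemma}\label{generating}
Let $V$ be a $T^2$-invariant open subset of a smooth toric surface, with toric boundary $\Delta$ and logarithmic coordinates $m+i\theta$. Let $u(m)$ be a function on $V\setminus\Delta$ such that $dd^cu$ extends to a smooth semi-positive form on $V$. Put $u_j=\partial u/\partial m_j$ and
\[
u^\perp=(u_2,-u_1),\qquad x=m-u^\perp,\qquad y=m+u^\perp .
\]
Then $h:(m,\theta)\mapsto(x,\theta)$ extends to a local diffeomorphism from $V$ to the toric surface. Where $h$ is injective, $x\mapsto y$ has Jacobian $1$, and the form \eqref{ansatz} satisfies $\Psi'-\Psi=2h_*dd^cu$. Moreover $F\ge0$, and $F>0$ at the images of the points where $dd^cu>0$.
\end{lemma}
\begin{proof}
Both $m\mapsto x$ and $m\mapsto y$ have Jacobian $1+\det{\rm Hess}\,u\ge1$. Also $q=2\,{\rm Hess}\,u$ and
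\[
[dy-dx,d\theta]=2(du_1\wedge d\theta_1+du_2\wedge d\theta_2)=2\,dd^cu .
\]
This proves the lemma off $\Delta$.

Up to sign, $du_j$ is the contraction of $dd^cu$ with $\partial_{\theta_j}$. So $u^\perp$ is smooth on $V$, and so is $h(\xi)=\exp(-u^\perp(\xi))\cdot\xi$, where the dot is the action of $(\C^*)^2$. The differential of $h$ is the composition of ${\rm id}-du_2\otimes\partial_{m_1}+du_1\otimes\partial_{m_2}$ with the differential of a biholomorphism. After a monomial change of coordinates in $SL(2,\Z)$, a given point of $\Delta$ lies on $\{z=0\}$. There $\partial_{m_1}$, $\partial_{\theta_1}$ and $du_1$ all vanish. So $dh$ is a complex linear isomorphism at this point, and $F=2h_*dd^cu$ there.
\end{proof}

\begin{lemma}\label{positive}
In the models {\rm (1)} and {\rm (2)}, $\Omega$ has a partner of the form \eqref{ansatz} with $F>0$, where $D_+=\{w=0\}$ and $D_-=\{z=0,\,w\neq0\}$.
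\end{lemma}
\begin{proof}
In model (1) put $Y=\C^*\times\C$, so that $\hat S=Y\cup\{z=0,\,w\ne0\}$ in both models. Take a second copy of $Y$, with logarithmic coordinates $m+i\theta$, and let $V\subset Y$ be the set where $|w|<1$. On $V\setminus\Delta=\{m_2<0\}$ we use
\[
u=u^0+\tfrac14{\rm Li}_2(e^{2m_2}),\qquad\text{so that}\qquad u_2=u^0_2-\tfrac12\log(1-e^{2m_2}),
\]
with $u^0$ chosen as follows. (The dilogarithm is familiar from the generalized K\"ahler potential of the standard Hopf surface \cite{RSS}.)

In model (1), $\Gamma$ translates $x$ along a line $x_2=cx_1$ with $c>0$. Take $u^0=\frac c2m_1^2$. Translating $m$ by $(t,0)$ translates $x$ by $(t,ct)$. In this way $\Gamma$ acts on $m$.

In model (2), take $c=-\log|\alpha|/(2n)>0$ and
\[
u^0=c\log\sum_{j\in\Z}\exp\big(2jm_1+j(j-1)(m_2-1)\big),\qquad m_2<1 .
\]
In the $j$-th chart $(\xi,\eta)$ of $Y$, divide the series by its $j$-th term. The result is a combination, with positive coefficients, of the functions $|\xi^{l(l+1)/2}\eta^{l(l-1)/2}|^2$, $l\in\Z$, and it converges locally uniformly for $|\xi\eta|<e$. These functions include $1$, $|\xi|^2$ and $|\eta|^2$, so $dd^cu^0$ is a K\"ahler form on $\{|w|<e\}\subset Y$.

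The shear $\varsigma(m)=(m_1+m_2-1,m_2)$ satisfies $u\circ\varsigma=u-2cm_1$. Differentiating this identity gives
\[
x\circ\varsigma=(x_1+x_2-1-2c,\ x_2-2c).
\]
So $\varsigma^n$ acts on $x$ by $(x_1+nx_2+\kappa,\ x_2+\log|\alpha|)$ for some constant $\kappa$. After rescaling the coordinate $w$ of $\hat S$, this is the action of the generator of $\Gamma$. We let the generator act on $m$ by $\varsigma^n$.

In both models, let $\Gamma$ act on $\theta$ as it does on $\hat S$. Then $h$ is equivariant. The actions on $m$ and $x$ have the same linear part, hence so does the action on $y=2m-x$. Also $dd^cu>0$ on $V$, so Lemma~\ref{generating} applies there.

Next we add $D_-$. On $V\cap\{w\ne0\}$ use the coordinates $(\zeta,m_1,\theta_2)$, where $\zeta=\sqrt{1-e^{2m_2}}\,e^{i\theta_1}$. Let $\bar V$ be the manifold obtained from $V$ by adding $\{\zeta=0\}$. Since $m_2=\frac12\log(1-|\zeta|^2)$ is smooth on $\bar V\cap\{w\neq 0\}$, the map $h$ extends smoothly by
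\[
z=\zeta\,e^{m_1-u^0_2},\qquad w=e^{m_2+u^0_1+i\theta_2}.
\]
Along $\zeta=0$, the form $dz$ is a positive multiple of $d\zeta$, and $dx_2=u^0_{11}\,dm_1$ with $u^0_{11}>0$. So $h:\bar V\to\hat S$ is a local diffeomorphism. Furthermore
\[
\Psi'+\Psi=2[dm,d\theta]=2\,dm_1\wedge d\theta_2+\frac{i\,d\zeta\wedge d\bar\zeta}{1-|\zeta|^2}
\]
is smooth, and along $\zeta=0$ it is a positive $(1,1)$-form for $J$.

It remains to see that $h$ is bijective. If $x(m)=x(m')$, then $m-m'$ is orthogonal to $\nabla u(m)-\nabla u(m')$, so $m=m'$ by strict convexity. Thus the local diffeomorphism $h$ is injective on a dense open set, and hence everywhere.

Finally, $\Gamma$ acts cocompactly on $\bar V$. This is clear in model (1). In model (2), a power of $\varsigma$ moves any $m$ into $\{m_2-1\le m_1\le0\}$, where the chart coordinates satisfy $|z|\le1$ and $|w/z|\le e$. So the image of $h$ projects to an open and compact subset of $S$. Being $\Gamma$-invariant, it is all of $\hat S$.
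\end{proof}

To deal with blow-ups, we make the structure degenerate near the centres and restore positivity afterwards. The idea of blowing up to a degenerate structure and then deforming it comes from Cavalcanti and Gualtieri~\cite{CG}.

\begin{lemma}\label{flat}
Let $(S,D)$ be as in Lemma~\ref{models}, and let $\Sigma\subset D$ be finite. There are a partner $\Psi'$ of $\Omega$ and a compact set $N=N_+\sqcup N_-$, which is the closure of its interior and contains $\Sigma$ in its interior, such that:
\begin{enumerate}
\item[\rm (a)] $\Psi'=\pm\Psi$ on $N_\pm$, and $F>0$ outside $N$;
\item[\rm (b)] $\beta_0\pm dd^c\psi>0$ on $N_\pm$, for some smooth function $\psi$ and some closed real $(1,1)$-form $\beta_0$ supported in the interior of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it Models {\rm (1)} and {\rm (2)}.} Start from the partner given by Lemma~\ref{positive}. Let $O\subset\hat S$ be the $T^2$-orbit of a lift of a point of $\Sigma$. We modify $\Psi'$ in a $T^2$-invariant way in an arbitrarily small neighbourhood of $O$. The stabilizer of $O$ in $\Gamma$ lies in $T^2$, so the modification descends to $S$. Exchanging $z$ and $w$ replaces $\Omega$ by $-\Omega$ and interchanges the roles of $D_\pm$, so we may assume that $O$ lies over $D_+$. In a toric chart, $O$ is the origin or a circle in the axis $\{z=0\}$.

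The form $B=\Psi'-\Psi=[d(y-x),d\theta]$ is smooth near $O$. Along $O$ it equals $F>0$, because $2iB^{0,2}=\sigma\lrcorner B^2$. Contracting $B$ with the $\partial_{\theta_j}$ shows that $v=(y-x)/2$ is smooth. Adding a constant to $y$, we arrange that $v=0$ on $O$. By the computation in Lemma~\ref{generating}, the map $\xi\mapsto\exp(v(\xi))\cdot\xi$ has differential ${\rm id}$ along $O$. So it is a diffeomorphism near $O$; call its inverse $h$.

In the coordinates $m=x+v$, the Jacobian condition says that $v_1dm_2-v_2dm_1$ is closed. This form is smooth. Indeed, $dv_2$ vanishes along $\{z=0\}$, so the invariant function $v_2$ is divisible by $|z|^2$; the same holds for $v_1$ and $|w|^2$ when $O$ is the origin. Thus $v=u^\perp$ for a smooth invariant function $u$, with $u=0$ and $du=0$ on $O$. Moreover $2dd^cu=h^*B$ is positive near $O$. By invariance, $u$ then has a transversally non-degenerate minimum along $O$.

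For small $\varepsilon>0$, choose a smooth convex function $\chi$ with $\chi=0$ on $[0,\varepsilon]$, $\chi'>0$ on $(\varepsilon,\infty)$ and $\chi'=1$ on $[2\varepsilon,\infty)$. Apply Lemma~\ref{generating} to $\chi(u)$. The resulting local diffeomorphism agrees with $h$ outside $\{u\le2\varepsilon\}$. It is therefore a one-sheeted covering of the image of $h$, that is, a diffeomorphism. The new form $\Psi'$ agrees with the old one outside $h(\{u\le2\varepsilon\})$. It equals $\Psi$ on $\{u\le\varepsilon\}$, and has $F>0$ elsewhere.

Do this for each of the orbits determined by $\Sigma$, and let $N$ be the union of the images in $S$ of the sets $\{u\le\varepsilon\}$. Then (b) holds with $\beta_0=0$ and $\psi=\pm u$ near $N_\pm$.

\smallskip
{\it Model {\rm (3)}.} After a real linear change of the coordinates $x$, of determinant $1$, we have $W=\{x_1>0\}$, and $f$ acts by $(kx_1,k^{-1}x_2)$. The invariant function $\tau=x_1x_2$ is proper on $S\setminus D$, and tends to $\pm\infty$ at the two cycles $D_\pm$.

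Choose a smooth function $\rho(\tau)$ with $|\rho'|\le1$, such that $\rho=|\tau|$ for $|\tau|\ge1$ and $\rho>|\tau|$ for $|\tau|<1$. Put
\[
r=\tau/\rho,\qquad y=(r\,x_1,\ \rho/x_1).
\]
This map commutes with $f$. With $t=\log x_1$, we have $dy_1\wedge dy_2=dt\wedge d\tau=dx_1\wedge dx_2$, and
\[
q=\rho(1-r^2)\,dt^2-\rho'(1-r^2)\,dt\,d\tau+\rho^{-1}(1-r\rho')\,d\tau^2 .
\]
The determinant of $q$ is $\frac14(1-r^2)\big((2-r\rho')^2-\rho'^2\big)$. So $q>0$ for $|\tau|<1$, while $y=\pm x$ for $\pm\tau\ge1$. This gives (a), with $N_\pm=D_\pm\cup\{\pm\tau\ge1\}$.

As the intersection matrix of $D$ is negative definite, some divisor supported on $D$ has positive degree on every component of $D$. It has a Chern form $\beta_0$ which is positive near $D$ and supported in the interior of $N$. The function $-\log|\tau|=-\log x_1-\log|x_2|$ is strictly plurisubharmonic. Let $\chi$ be smooth and convex, constant on $(-\infty,-R]$, with $\chi'>0$ on $(-R,\infty)$. Then (b) holds with $\psi=\pm c\,\chi(-\log|\tau|)$ near $N_\pm$, if first $R$ and then $c$ are taken large enough.
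\end{proof}

\begin{proof}[Proof of Proposition~\ref{gk}]
By Section~\ref{s:prelim}, the given divisor comes from a disconnected anti-canonical divisor $D$ on the minimal model $S$, and all the centres of the blow-ups lie over a finite set $\Sigma\subset D$. Apply Lemma~\ref{flat}, and pull $\Omega$, $\Psi'$, $N$, $\psi$ and $\beta_0$ back to $X$.

Since $\Psi'=\pm\Psi$ near the exceptional curves, $\Psi'$ is still a partner of $\Omega$, and (a) still holds. To preserve (b), add to $\beta_0$ at each blow-up a small multiple of a Chern form of $\cO(-E)$ which is positive along $E$ and supported near $E$.

On $N_\pm$ we have $J'=\pm J$. So the closed form $\beta=\beta_0+dd^c_{J'}\psi$ is of type $(1,1)$ for $J'$, and it equals $\beta_0\pm dd^c\psi>0$ on $N_\pm$. Lemma~\ref{deform} completes the proof.
\end{proof}

\section{The classification--Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
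Suppose that $D$ is the divisor of a bihermitian structure. By Proposition~\ref{known}, the minimal model $S$ is Hopf or Kato, $\mu\ge1$, and $D$ is disconnected if $\mu=1$. Assume that $\mu>1$. If $k(X)=1$, then (i) holds. Otherwise let $D_S$ be the induced divisor on $S$.

If $S$ is Inoue--Hirzebruch, the square of $d\log z\wedge d\log w$ shows that $\cK_S^{-2}\cong\cO(2\Lambda)$. By negative definiteness $D_S=\Lambda$. Then $\cL_\mu^2$ is trivial, which contradicts $\mu>1$. If $S$ is intermediate, \eqref{adjunction} holds for $D_S$, so $D_S$ and $D$ are connected. Proposition~\ref{known}(b) and Theorem~\ref{lck} then give $\mu>k(X)$.

Conversely, case (ii) is Proposition~\ref{gk}. In case (i), $X$ has a closed positive $(1,1)$-form $\omega$ with values in $\cL_\mu^{-1}$. If $S$ is Kato, this is Theorem~\ref{lck}. If $S$ is Hopf, every $\cL_\mu$ with $\mu>1$ is the Lee bundle of an lcK metric on $S$ by \cite[Prop.~5.1]{AD16}, and hence on $X$ by \cite{vuletescu}. Now apply Lemma~\ref{deform} with $D_+=D$, $\Psi'=\Psi$, $N=X$ and $\beta=\omega$.
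\end{proof}

\begin{proof}[Proof of Corollary~\ref{list}]
We determine when a divisor as in Theorem~\ref{main} exists.

{\it Hopf surfaces.} The groups in (a) qualify, through the bivector $P\,\partial_z\wedge\partial_w$ with $P=zw$, $P=1$ and $P=w^{n+1-\ell}$ respectively. Conversely, by Lemma~\ref{models} we may assume that $\mu>1$. Recall that $\Gamma$ centralizes $\gamma_0$.

If $\gamma_0=(\alpha^nz+w^n,\alpha w)$, then $\Gamma$ consists of maps $(c^nz+bw^n,cw)$. As there is only one curve, $P$ is a constant multiple of $w^{n+1-\ell}$ with $\ell\le n+1$. These maps multiply the bivector by $c^{-\ell}$. So $c^\ell>0$, and $\mu>1$ gives $\ell\ge1$.

If $\gamma_0$ is diagonal but not scalar, then either $\Gamma$ is diagonal, or $\alpha_1=\alpha_2^n$ and $\Gamma$ consists of maps $(az+bw^n,cw)$. In the latter case $\Gamma$ acts on $z/w^n$ through a finite group of affine maps. This group has a fixed point, so $\Gamma$ can be diagonalized.

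If $\gamma_0$ is scalar, then $\Gamma$ is linear with finite image in $PGL(2,\C)$, and $P$ is homogeneous of degree $0$ or $1$. In degree $1$ there is an invariant line, and $\Gamma$ can be diagonalized. In degree $0$ we have $\det\Gamma\subset\R_+^*$, so $\Gamma$ is conjugate to a subgroup of $\R_+^*\cdot SU(2)$.

{\it Cases {\rm (E)} and {\rm (H)}.} Parabolic and hyperbolic Inoue surfaces satisfy (ii). On any other Enoki surface, $D$ would be a multiple of the cycle $\Lambda$, by \eqref{adjunction}. This is impossible, as $\Lambda^2=0$ and $\cK^2=-b_2<0$. On a half Inoue surface, the argument above gives $D=\Lambda$ and $\mu=1$, and $\Lambda$ is connected.

{\it Case {\rm (I)}} (compare \cite{DO,OT}). Here $D$ is connected, so only (i) can occur. Near $0$, a section of $\cK^{-1}\otimes\cL_\mu$ has the form $w^jv\,\partial_z\wedge\partial_w$ with $v(0)\ne0$. Since $\det df=k\lambda w^{s+k-1}$, the relation $f^*\Omega=\mu^{-1}\Omega$ gives
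\[
j(k-1)=s+k-1,\qquad\mu=(k\lambda)^{-1}.
\]
Conversely, if these equations hold, then $w^j\partial_z\wedge\partial_w$ defines a meromorphic section of $\cK^{-1}\otimes\cL_\mu$ whose divisor is supported on $\Lambda$. This divisor is effective, by \eqref{adjunction} and negative definiteness. Finally, $\mu>k$ means that $0<\lambda<k^{-2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} V.~Apostolov, {\it Bihermitian surfaces with odd first Betti number}, Math. Z. {\bf 238} (2001), 555--568.

\bibitem{ABD} V.~Apostolov, M.~Bailey and G.~Dloussky, {\it From locally conformally K\"ahler to bi-Hermitian structures on non-K\"ahler complex surfaces}, Math. Res. Lett. {\bf 22} (2015), 317--336.

\bibitem{AD} V.~Apostolov and G.~Dloussky, {\it Bihermitian metrics on Hopf surfaces}, Math. Res. Lett. {\bf 15} (2008), arXiv:0710.2266.

\bibitem{AD16} V.~Apostolov and G.~Dloussky, {\it Locally conformally symplectic structures on compact non-K\"ahler complex surfaces}, Int. Math. Res. Not. (2016), arXiv:1501.02687.

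\bibitem{AD23} V.~Apostolov and G.~Dloussky, {\it Twisted differentials and Lee classes of locally conformally symplectic complex surfaces}, Math. Z. {\bf 303} (2023), arXiv:2204.02122.

\bibitem{AGG} V.~Apostolov, P.~Gauduchon and G.~Grantcharov, {\it Bihermitian structures on complex surfaces}, Proc. London Math. Soc. (3) {\bf 79} (1999), 414--428; {\it Corrigendum}, {\bf 92} (2006), 200--202.

\bibitem{boulanger} L.~Boulanger, {\it Toric generalized K\"ahler structures}, arXiv:1509.06785.

\bibitem{brunella} M.~Brunella, {\it Locally conformally K\"ahler metrics on Kato surfaces}, Nagoya Math. J. {\bf 202} (2011), 77--81.

\bibitem{CG} G.~R.~Cavalcanti and M.~Gualtieri, {\it Blowing up generalized K\"ahler $4$-manifolds}, Bull. Braz. Math. Soc. {\bf 42} (2011), arXiv:1106.1481.

\bibitem{D84} G.~Dloussky, {\it Structure des surfaces de Kato}, M\'em. Soc. Math. France (N.S.) {\bf 14} (1984).

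\bibitem{D88} G.~Dloussky, {\it Une construction \'el\'ementaire des surfaces d'Inoue--Hirzebruch}, Math. Ann. {\bf 280} (1988), 663--682.

\bibitem{D06} G.~Dloussky, {\it On surfaces of class ${\rm VII}_0^+$ with numerically anticanonical divisor}, Amer. J. Math. {\bf 128} (2006), 639--670.

\bibitem{DO} G.~Dloussky and K.~Oeljeklaus, {\it Vector fields and foliations on compact surfaces of class ${\rm VII}_0$}, Ann. Inst. Fourier {\bf 49} (1999), 1503--1545.

\bibitem{favre} C.~Favre, {\it Classification of $2$-dimensional contracting rigid germs and Kato surfaces: I}, J. Math. Pures Appl. {\bf 79} (2000), 475--514.

\bibitem{FP10} A.~Fujiki and M.~Pontecorvo, {\it Anti-self-dual bihermitian structures on Inoue surfaces}, J. Differential Geom. {\bf 85} (2010), 15--72.

\bibitem{FP19} A.~Fujiki and M.~Pontecorvo, {\it Bi-Hermitian metrics on Kato surfaces}, arXiv:1607.00192.

\bibitem{goto} R.~Goto, {\it Unobstructed K-deformations of generalized complex structures and bi-Hermitian structures}, Adv. Math. {\bf 231} (2012), 1041--1067.

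\bibitem{HL} R.~Harvey and H.~B.~Lawson, {\it An intrinsic characterization of K\"ahler manifolds}, Invent. Math. {\bf 74} (1983).

\bibitem{hitchin} N.~J.~Hitchin, {\it Bihermitian metrics on Del Pezzo surfaces}, J. Symplectic Geom. {\bf 5} (2007), 1--8.

\bibitem{inoue} M.~Inoue, {\it New surfaces with no meromorphic functions}, Proc. ICM (Vancouver, 1974), 423--426; {\it II}, in: Complex Analysis and Algebraic Geometry, Iwanami Shoten, 1977.

\bibitem{kodaira} K.~Kodaira, {\it On the structure of compact complex analytic surfaces, II}, Amer. J. Math. {\bf 88} (1966), 682--721.

\bibitem{lebrun} C.~LeBrun, {\it Anti-self-dual Hermitian metrics on blown-up Hopf surfaces}, Math. Ann. {\bf 289} (1991), 383--392.

\bibitem{OT} K.~Oeljeklaus and M.~Toma, {\it Logarithmic moduli spaces for surfaces of class VII}, Math. Ann. {\bf 341} (2008), 323--345.

\bibitem{P} M.~Pontecorvo, {\it Bi-Hermitian and locally conformally K\"ahler surfaces}, arXiv:2501.06068.

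\bibitem{RSS} M.~Ro\v{c}ek, K.~Schoutens and A.~Sevrin, {\it Off-shell WZW models in extended superspace}, Phys. Lett. B {\bf 265} (1991), 303--306.

\bibitem{SU} J.~Streets and Y.~Ustinovskiy, {\it Classification of generalized K\"ahler--Ricci solitons on complex surfaces}, arXiv:1907.03819.

\bibitem{vuletescu} V.~Vuletescu, {\it Blowing-up points on l.c.K. manifolds}, Bull. Math. Soc. Sci. Math. Roumanie {\bf 52} (2009), 387--390.

\end{thebibliography}
\end{document}
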